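\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\grad}{\nabla}
\newcommand{\bgrad}{\pmb{\nabla}}
\newcommand{\bphi}{\pmb{\phi}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\br}[1]{\langle#1\rangle}
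\newcommand{\z}[1]{\mathring{#1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}

\title[Large steady Navier-Stokes waves over bathymetry]{Large steady waves for the free boundary Navier-Stokes equations over variable bathymetry: shallow water reduction and strong forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study periodic steady solutions to the free boundary incompressible Navier-Stokes equations, in two and three dimensions, for a layer of aspect ratio $\ep$ over an arbitrary smooth bathymetry. We prove that, on sets of solutions of any prescribed size, this problem and the viscous shallow water system are equivalent to two finite dimensional analytic equations that differ by $O(\ep^2)$. Consequently every nondegenerate shallow water solution, however large, is a limit of Navier-Stokes solutions, and the Navier-Stokes system inherits global continua of solutions from the model. For flow down an incline we obtain existence theorems with no breakdown alternative. Over any bathymetry, thin steady flows exist for every strength of the incline in two dimensions, and for every sufficiently large strength in three. Both statements are new for the shallow water system as well. Over a flat bed, with large surface tension, we construct Navier-Stokes roll waves with arbitrarily large ratio of crest depth to trough depth.
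\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Navier-Stokes equations in a thin layer}

Fix $d\in\{1,2\}$, a torus $\T=\prod_{j=1}^d\R/L_j\mathbb{Z}$, and a bathymetry $\beta\in C^\infty(\T)$ with $\min\beta=0$. We never assume that $\beta$ is small. Given an aspect ratio $0<\ep<1$, a viscous fluid fills the region
\[
\Omega=\{(x,y)\in\T\times\R:-\ep(1+\beta(x))<y<\ep\eta(x)\}.
\]
The free surface function $\eta$ is unknown. It has mean zero, which fixes the volume, and the rescaled depth $h=1+\beta+\eta$ is positive. Let $\Sigma$ and $\Sigma_b$ be the upper and lower boundaries of $\Omega$. The velocity $w=(w_\parallel,w_\perp):\Omega\to\R^d\times\R$ and the pressure $p$, with its hydrostatic part removed, satisfy
\begin{equation}\label{NS}
\begin{cases}
w\cdot\bgrad w+\bgrad p-\pmb{\Delta}w=\kappa\,(f(x,y/\ep),0),\quad\bgrad\cdot w=0&\text{in }\Omega,\\
(\mathbb{D}w-pI)\mathcal{N}+(G\eta-\sigma\mathcal{C}_\ep(\eta))\mathcal{N}=\kappa T\mathcal{N},\quad w\cdot\mathcal{N}=0&\text{on }\Sigma,\\
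[\mathbb{D}w\,\nu+\ep A(w+\gamma e_1)]_{\mathrm{tan}}=0,\quad w\cdot\nu=0&\text{on }\Sigma_b.
\end{cases}
\end{equation}
Here $\bgrad=(\grad,\pd_y)$, $\mathbb{D}w=\bgrad w+\bgrad w^{\mathrm t}$, $\mathcal{N}=(-\ep\grad\eta,1)$, $\nu$ is the outward unit normal, and
\[
\mathcal{C}_\ep(\eta)=\grad\cdot\frac{\grad\eta}{\sqrt{1+\ep^2|\grad\eta|^2}},\qquad T=\begin{pmatrix}\tau&\ep\xi\\\ep\xi^{\mathrm t}&\psi\end{pmatrix}(x,\eta(x)).
\]
The constants $A>0$, $G\ge0$, and $\sigma>0$ measure bed friction, normal gravity, and surface tension. The bulk force $f$ and the stress components $\xi$, $\psi$, $\tau=\tau^{\mathrm t}$ are fixed real functions on $\T\times\R$. We assume that they extend to entire functions of the last variable with values in $H^r(\T)$ for every $r$.

There are two free parameters, $\lambda=(\kappa,\gamma)\in\R^2$. The first is the strength of the forcing. Stationary flows have $\gamma=0$. When $\beta=0$, a solution with $\gamma\neq0$ is a wave traveling at speed $\gamma$, viewed in its own frame. The main example is the \emph{gravity driven} case $f=e_1$, $T=0$, which describes flow down an incline of strength $\kappa$. After a dilation by $1/\ep$, system~\eqref{NS} describes a fluid with unit density and viscosity, surface tension $\sigma$, and depth $h$, over a bed with periods $L_j/\ep$.

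\subsection{The shallow water model}

A formal expansion in $\ep$, see \cite{Marche} and \cite[Appendix B]{ST}, leads from~\eqref{NS} to the following system for $U:\T\to\R^d$ and $\eta$:
\begin{equation}\label{SW}
\begin{cases}
\grad\cdot(hU)=0,\\
\grad\cdot(hU\otimes U)+A(U+\gamma e_1)-\grad\cdot(h\mathbb{S}U)+h(G-\sigma\Delta)\grad\eta=\kappa\Phi,
\end{cases}
\end{equation}
where $\mathbb{S}U=\grad U+\grad U^{\mathrm t}+2(\grad\cdot U)I$ and
\[
\Phi=\int_{-1-\beta}^{\eta}f(\cdot,y)\,\mathrm{d}y+h\grad(\psi(\cdot,\eta))+(\psi I-\tau)(\cdot,\eta)\grad\eta+\xi(\cdot,\eta).
\]
For $d=2$, $\sigma=1$, and $\gamma=0$, Stevenson and Tice \cite{ST} constructed a curve of periodic solutions to~\eqref{SW} that passes through the state of rest and along which
\begin{equation}\label{Theta}
\Theta=\max h+\frac{1}{\min h}+|\kappa|
\end{equation}
tends to infinity. Their work raises two questions. Since the derivation of~\eqref{SW} is formal, do its large solutions correspond to actual viscous flows? And since $\Theta$ may diverge while $\kappa$ stays bounded, do steady flows down an uneven incline exist when the incline is strong? This paper addresses both.

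\subsection{Previous work}

The classical existence theory for steady viscous free surface flows is perturbative; see Pukhnachev \cite{Puk}, Abergel and Bona \cite{AB}, and Nazarov and Pileckas \cite{NP}. Small forced waves over a flat bed were constructed by Leoni and Tice \cite{LT}, Koganemaru and Tice \cite{KT}, and Stevenson and Tice \cite{STslow}.

Three recent papers treat large Navier-Stokes waves, each over a flat bed. Banihashemi and Nguyen \cite{BaN} construct slowly traveling waves near large static states held in place by a surface pressure. Abraham and Wheeler \cite{AW} obtain a global curve of two dimensional roll waves on a no-slip incline. That curve either blows up in one of several ways or closes into a loop, so no lower bound on the amplitude results. The work closest to ours is the construction of bores by Stevenson and Tice \cite{STbore}. They lift a family of heteroclinic orbits of a second order shallow water ODE to two dimensional Navier-Stokes solutions, in a scaling in which capillarity disappears in the limit. We lift all nondegenerate periodic solutions, and also global continua, in two and three dimensions, with bathymetry and capillarity.

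For the initial value problem, thin layer approximations have been justified by Bresch and Noble \cite{BN07,BN11}, G\"unther and Prokert \cite{GP}, Ueno and Iguchi \cite{UI}, and Yu \cite{Yu}. These results compare evolutions and do not produce nontrivial steady states. At the level of model equations, roll waves go back to Dressler \cite{Dressler} and, with viscosity, to Merkin and Needham \cite{MN}. For~\eqref{SW} with a flat bed, Stevenson \cite{S} constructed small two dimensional roll waves, and Meng and Tice \cite{MT} constructed capillary bores.

\subsection{Main results, discussion, and outline}

Fix an integer $s\ge6$. A solution to~\eqref{NS} is a tuple $(w,p,\eta,\lambda)$ with $\eta\in H^{s+3/2}(\T)$, $w\in C^2(\overline\Omega)$, and $p\in C^1(\overline\Omega)$. A solution to~\eqref{SW} is a smooth tuple $(U,\eta,\lambda)$, and we regard~\eqref{SW} as the case $\ep=0$. The \emph{discharge} of a solution is $q=\ep^{-1}\int w_\parallel\,\mathrm{d}y$ if $\ep>0$, and $q=hU$ if $\ep=0$. For $M\ge1$ we let $\sS_\ep(M)$ be the set of solutions with
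\[
\norm{\eta}_{H^{s+3/2}}\le M,\qquad\min h\ge1/M,\qquad|\lambda|\le M.
\]
No condition is placed on the velocity. Let $\Pi_N$ be the projection onto frequencies $|k|\le N$. Let $F_N$ be the finite dimensional space of real pairs $(q,\eta)$ that are fixed by $\Pi_N$ and have $\int\eta=0$.

\subsubsection{Results for general forcing}

Our first theorem says that, for steady flows, the shallow water limit is a regular perturbation.

\begin{mainthm}[Proved in Section~\ref{sec:reduction}]\label{T1}
For every $M\ge1$ there exist $N\in\N$, constants $\ep_0,C,M'>0$, a bounded open set $\cO\subset F_N\times\R^2$, and real analytic maps $g_\ep:\cO\to F_N$, $0\le\ep\le\ep_0$, with the following properties.
\begin{enumerate}
\item There is a set of solutions $\mathscr{Z}_\ep$, with $\sS_\ep(M)\subseteq\mathscr{Z}_\ep\subseteq\sS_\ep(M')$, that is carried bijectively onto $g_\ep^{-1}\{0\}$ by passing to the low modes $(\Pi_Nq,\Pi_N\eta,\lambda)$. The image of $\sS_\ep(M)$ lies in a compact subset of $\cO$ that does not depend on $\ep$.
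\item We have $\sup_{\cO}|g_\ep-g_0|\le C\ep^2$, and each derivative of $g_\ep$ is bounded uniformly in $\ep$. In particular, $g_\ep\to g_0$ in $C^\infty(\cO)$.
\item Let $\ep>0$. If the low modes of $(w,p,\eta_\ep,\lambda_\ep)\in\mathscr{Z}_\ep$ and $(U,\eta,\lambda)\in\mathscr{Z}_0$ are at distance $\delta$, then
\begin{equation}\label{error}
|\lambda_\ep-\lambda|+\norm{\eta_\ep-\eta}_{H^{s-2}}+\sup_\Omega|w_\parallel-U|+\ep\sup_\Omega|w_\perp|\le C(\ep^2+\delta).
\end{equation}
\end{enumerate}
\end{mainthm}

Linearize~\eqref{SW} at a solution, allowing smooth variations $(\dot U,\dot\eta,\dot\lambda)$ with $\int\dot\eta=0$. We call the solution \emph{nondegenerate} if the linearized system has no nonzero solution with $\dot\lambda=0$. We call it \emph{regular} if the solutions of the linearized system form a space of dimension two. The second notion is weaker and accommodates folds and translation invariance. A solution to~\eqref{SW} \emph{lifts} if for all small $\ep>0$ there is a solution to~\eqref{NS} for which the left side of~\eqref{error} is $O(\ep^2)$.

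\begin{mainthm}[Proved in Section~\ref{sec:conclusions}]\label{T2}
The following hold.
\begin{enumerate}
\item Every regular solution to~\eqref{SW} lifts.
\item Every nondegenerate solution lifts with $\lambda_\ep=\lambda$. For each $M$ there is $\delta>0$ such that, for small $\ep$, no other element of $\sS_\ep(M)$ with this $\lambda$ has discharge and surface within $\delta$ of $(hU,\eta)$ in $L^2$.
\item If $\ep_j\to0$, every sequence of solutions in $\sS_{\ep_j}(M)$ has a subsequence along which the left side of~\eqref{error} tends to zero for some solution to~\eqref{SW}.
\item For every $R\ge2+\max\beta$ there are $M$ and $\ep_0>0$ such that, for $0\le\ep\le\ep_0$ and each choice of sign, $\sS_\ep(M)$ contains a connected set of solutions with $\gamma=0$ and $\pm\kappa\ge0$ that joins the state of rest to a solution with $\Theta\ge R$.
\end{enumerate}
\end{mainthm}

Connectedness refers to the topology of the flattened unknowns in Section~\ref{sec:map}. The fourth item is the Navier-Stokes counterpart of the periodic large data theorem of \cite{ST}.

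\subsubsection{Results for gravity driven flow}

When $d=2$ we write $u^\flat(x_2)$ for the average of $u$ in $x_1$, and $u^\sharp=u-u^\flat$. We set $H=1+\beta^\flat$ and let $V(x_2)$ be the periodic solution of $AV-(HV')'=H$.

\begin{mainthm}[Proved in Section~\ref{sec:conclusions}]\label{T3}
Consider the gravity driven case with $\gamma=0$, for arbitrary $\beta$, $A$, $G$, and $\sigma$.
\begin{enumerate}
\item Let $d=1$. Then~\eqref{SW} has a solution for every $\kappa\in\R$. For every $K>0$ there is $\ep_0>0$ such that, for $0<\ep\le\ep_0$, the two dimensional system~\eqref{NS} has a solution for every $\kappa\in[-K,K]$. These solutions may be taken in a single connected set containing the state of rest.
\item Let $d=2$. There are $\kappa_0,C>0$ such that for every $\kappa\ge\kappa_0$ system~\eqref{SW} has a nondegenerate solution with
\begin{equation}\label{fast}
\norm{\eta+\beta^\sharp}_{H^3}+\norm{U/\kappa-Ve_1}_{H^2}\le C/\kappa.
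\end{equation}
It lifts to a solution of the three dimensional system~\eqref{NS} with the same $\kappa$.
\end{enumerate}
\end{mainthm}

By~\eqref{fast}, the surface of a fast flow copies the streamwise relief of the bed. The flows in the second item can therefore be fully three dimensional, with a surface displacement as large as we please compared with the least rest depth.

\begin{mainthm}[Proved in Section~\ref{sec:conclusions}]\label{T4}
Consider the gravity driven case with $d=1$ and $\beta=0$. Fix $A>0$, $G\ge0$, the period, and $R>1$. There is $\sigma_0$ such that, for each $\sigma\ge\sigma_0$ and all sufficiently small $\ep>0$, system~\eqref{NS} has a solution with $\kappa>0$, $\gamma>0$, and $\max h>R\min h$.
\end{mainthm}

Three limitations should be noted. The threshold for $\ep$ is chosen after the size of the solution, so it depends on $\kappa$. For $d=2$ we do not decide whether solutions exist for intermediate values of $\kappa$. Finally, we treat neither solitary waves nor stability.

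\subsubsection{Discussion of techniques}

We follow the classical scheme, going back to \cite{Puk}, of solving for the velocity under a frozen impermeable surface and then updating the surface from the normal stress. For~\eqref{SW} the update gains a derivative. For~\eqref{NS} it gains nothing, because above the frequency $1/\ep$ the viscous normal stress has the same order as the curvature. The key point is that at those frequencies the update carries a factor $\ep$, the size of the capillary number. In suitable norms the gain at frequency $k$ is $\br{\ep k}/\br{k}$. This is enough to eliminate all high frequencies, and all vertical structure, by a contraction that is uniform in $\ep$.

The argument has no derivative to spare. We therefore use a smoothing flattening map and the Piola transform, as in Beale \cite{Beale}, with the smoothing acting at scale $\ep$. Similar coordinates appear in \cite{Yu}.

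For $d=1$, drying is excluded by an identity found by testing the momentum equation with $\eta/h$. It shows that the layer cannot become thin when the discharge is small, while the power balance gives the same conclusion when the discharge is not small. For $d=2$, we choose unknowns in which every term containing $\kappa$ is linear, and we use ellipticity with a parameter in the spirit of Agranovich and Vishik \cite{AV}. The roll waves come from a Poincar\'e-Melnikov argument.

\subsubsection{Outline}

Section~\ref{sec:spaces} introduces the function spaces and the flattening, and Section~\ref{sec:linear} solves the Stokes problem under a frozen surface. Section~\ref{sec:fixed} proves Theorem~\ref{T1}. Section~\ref{sec:large} concerns large solutions to~\eqref{SW}. The remaining theorems are proved in Section~\ref{sec:conclusions}.

\subsection{Conventions of notation}

We write $\br{t}=(1+|t|^2)^{1/2}$ and $D=-\mathrm{i}\grad$. The space $\z H^r$ consists of the mean zero elements of $H^r=H^r(\T)$. Constants implicit in $\lesssim$ and $O(\cdot)$ may depend on $s$, $M$, the data, and the physical parameters, but never on $\ep$. When we speak of holomorphic maps, all spaces are complexified and all products are extended bilinearly.

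\section{Analysis in thin layers}\label{sec:spaces}

In this section and the next, $s$ may be any integer with $s\ge3$.

\subsection{Function spaces}

Let $S=\T\times(0,1)$, with coordinates $(x,z)$, and write $\bar u=\int_0^1u\,\mathrm{d}z$.

\begin{defn}[Thin layer spaces]
For $\ep>0$ and $r\in\R$ we set $\cH^r=L^2_zH^r_x$ and $\cA^r=L^\infty_zH^r_x$. We define $\cW^r$ and $H^r_\pm$ by the norms
\[
\norm{u}_{\cW^r}^2=\norm{u}_{\cH^{r+1}}^2+\norm{\ep^{-1}\pd_zu}_{\cH^r}^2,\qquad\norm{\theta}_{H^r_\pm}=\norm{\br{\ep D}^{\pm1/2}\theta}_{H^r}.
\]
The space $\cV^r$ consists of the fields $\bphi=(\phi,\phi_\perp)\in\cW^r$ with $\phi_\perp=-\ep\int_0^z\grad\cdot\phi$. The subspace $\cV^r_\circ$ is defined by $\grad\cdot\bar\phi=0$.

For $\ep=0$, functions do not depend on $z$ and fields have no perpendicular component. Thus $\cH^r=\cA^r=H^r_\pm=H^r$ and $\cW^r=\cV^r=H^{r+1}$.
\end{defn}

The fundamental theorem of calculus and the bound $\br{\ep k}\le\br{k}$ give
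\begin{equation}\label{basic}
\norm{u-\bar u}_{\cA^r}\le\ep\norm{u}_{\cW^r},\qquad\norm{\theta}_{H^{s+1}_+}\le\norm{\theta}_{H^{s+3/2}}\le\norm{\theta}_{H^{s+2}_-}.
\end{equation}
In particular $\cW^r$ embeds in $\cA^r$ uniformly in $\ep$, and its members have traces in $H^r$ at $z=0$ and $z=1$.

\begin{lem}[Products]\label{lem:products}
Let $t\ge2$ and $|r|\le t$. Multiplication is bounded, uniformly in $\ep$, as a map
\[
\cA^t\times\cA^r\to\cA^r,\quad\cA^t\times\cH^r\to\cH^r,\quad\cH^t\times\cA^r\to\cH^r,\quad\cW^t\times\cW^r\to\cW^r,\quad H^t_+\times H^t_+\to H^t_+.
\]
\end{lem}
\begin{proof}
For the first three, apply the bound $H^t\times H^r\to H^r$ for each $z$. The norm of $u$ in $\cW^r$ is equivalent to that of $(u,\grad u,\ep^{-1}\pd_zu)$ in $\cH^r$, so the fourth follows from the Leibniz rule and~\eqref{basic}. The norm of $H^t_+$ is equivalent to $\norm{\cdot}_{H^t}+\ep^{1/2}\norm{\cdot}_{H^{t+1/2}}$, so the last follows from the tame product estimate.
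\end{proof}

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and define $\mathcal{E}\theta(\cdot,z)=z\,\chi(\ep(1-z)|D|)\theta$. Then $\mathcal{E}\theta$ vanishes at $z=0$ and equals $\theta$ at $z=1$.

\begin{lem}[Extension]\label{lem:extension}
For all $r\in\R$ we have $\norm{\mathcal{E}\theta}_{\cA^r}\lesssim\norm{\theta}_{H^r}$ and
\[
\norm{\pd_z\mathcal{E}\theta}_{\cW^r}+\norm{\ep\grad\mathcal{E}\theta}_{\cW^r}\lesssim\norm{\theta}_{H^{r+1}_+}.
\]
\end{lem}
\begin{proof}
The symbol is $e=z\chi(t(1-z))$ with $t=\ep|k|$. It is bounded, which gives the first claim. If $t\le1$ then $e=z$. If $t\ge1$ then $e$ is supported in $1-z\le2/t$, so $\norm{\pd_z^je}_{L^2_z}\lesssim t^{j-1/2}$ for $j=0,1,2$. In both cases
\[
\norm{\pd_ze}_{L^2_z}+t\norm{e}_{L^2_z}\lesssim\br{t}^{1/2},\qquad\ep^{-1}\norm{\pd_z^2e}_{L^2_z}\lesssim|k|\br{t}^{1/2}.
\]
The second claim follows from Plancherel's theorem.
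\end{proof}

\subsection{Flattening}

A real function $\eta\in\z H^{s+1}_+$ is \emph{$M$-admissible} if its norm is less than $M$ and $\min h>1/M$. For $\ep>0$ we define
\[
Y=(z-1)(1+\beta)+\mathcal{E}\eta,\qquad J=\pd_zY,\qquad B=\ep\grad Y,\qquad\mathfrak{F}(x,z)=(x,\ep Y(x,z)).
\]
Note that $\bar J=h$. For $\ep=0$ we put $J=h$.

\begin{lem}[Geometric coefficients]\label{lem:coefficients}
For every $M$ there are $\ep_0,\varrho>0$ such that the following hold for $0<\ep\le\ep_0$.
\begin{enumerate}
\item If $\eta$ is $M$-admissible, then $\norm{J-h}_{\cA^s}\lesssim\ep$ and $J\ge1/(2M)$. Hence $\mathfrak{F}$ is a diffeomorphism of $S$ onto $\Omega$.
\item On the complex $\varrho$-neighborhood of the $M$-admissible functions, the maps taking $\eta$ to
\[
J,\ 1/J,\ B\in\cW^s,\qquad Y,\ \grad Y\in\cA^s,\qquad\ep^{-1}(\mathcal{C}_\ep(\eta)-\Delta\eta)\in\z H^s_-
\]
are holomorphic and bounded uniformly in $\ep$. Moreover, $\norm{\mathcal{C}_\ep(\eta)-\Delta\eta}_{H^{s-1}}\lesssim\ep^2$.
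\end{enumerate}
\end{lem}
\begin{proof}
The maps $J$, $B$, $Y$, and $\grad Y$ are affine in $\eta$ and are bounded by Lemma~\ref{lem:extension}. The first item then follows from~\eqref{basic}.

For admissible $\eta$, the Moser estimate bounds $1/J$ in $\cA^s$, and the chain rule then bounds it in $\cW^s$. A Neumann series in the algebra $\cW^s$ extends this to a complex neighborhood. Finally, a power series in the algebra $H^s_+$ gives $\mathcal{C}_\ep(\eta)-\Delta\eta=\ep^2\grad\cdot c(\eta)$, where $c$ is bounded and holomorphic with values in $H^s_+$. The operator $\ep\grad$ is uniformly bounded from $H^s_+$ to $H^s_-$.
\end{proof}

Under $\mathfrak{F}$ the gradient $\bgrad$ becomes
\[
\bgrad^*=(\grad^*,(\ep J)^{-1}\pd_z),\qquad\grad^*=\grad-J^{-1}\grad Y\pd_z.
\]
As a combination of $\grad$ and $\ep^{-1}\pd_z$, this operator has the coefficients $1$, $B/J$, and $1/J$, all of which are bounded in $\cW^s$. We write $\mathbb{D}^*$ and $\mathbb{S}^*$ for $\mathbb{D}$ and $\mathbb{S}$ formed with these derivatives.

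The Piola transform is $\sR\bphi=(\phi/J,\phi_\perp+B\cdot\phi/J)$. By Lemma~\ref{lem:products}, $\sR$ and its inverse are uniformly bounded on $\cW^r$ and $\cA^r$ for $|r|\le s$. Since $\ep^{-1}\pd_zB=\grad J$, we have
\begin{equation}\label{piola}
J\,\bgrad^*\cdot\sR\bphi=\grad\cdot\phi+\ep^{-1}\pd_z\phi_\perp,\qquad\sR\bphi\cdot(-B,1)=\phi_\perp.
\end{equation}
Thus $\bphi\mapsto(\sR\bphi)\circ\mathfrak{F}^{-1}$ identifies $\cV^0$ with the solenoidal $H^1$ fields on $\Omega$ that are tangent to $\Sigma_b$. The product of such a field with $\mathcal{N}$ on $\Sigma$ is $-\ep\grad\cdot\bar\phi$. Hence $\cV^0_\circ$ corresponds to the fields that are tangent to both boundaries. The spaces $\cV^r$ and $\cV^r_\circ$ do not depend on $\eta$ and are invariant under translations in $x$.

\section{Linear analysis}\label{sec:linear}

For $\ep>0$ the dissipation, divided by $\ep$, defines the bilinear form
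\[
a_\eta(\bfm,\bphi)=\frac12\int_SJ\,\mathbb{D}^*\sR\bfm:\mathbb{D}^*\sR\bphi+A\int_{z=0}\br{B}\,\sR\bfm\cdot\sR\bphi.
\]
At $z=0$ we have $B=-\ep\grad\beta$, which does not depend on $\eta$. For $\ep=0$ we set
\[
a_\eta(m,\phi)=\int_\T h\,\mathbb{S}(m/h):\grad(\phi/h)+A\,(m/h)\cdot(\phi/h).
\]
By Lemmas~\ref{lem:products} and~\ref{lem:coefficients}, $a_\eta$ is uniformly bounded on $\cV^r\times\cV^{-r}$ for $|r|\le s$, and it depends holomorphically on $\eta$.

\begin{lem}[Uniform Korn inequality]\label{lem:korn}
If $\eta$ is $M$-admissible and $\ep\ge0$ is small in terms of $M$, then $\norm{\bfm}_{\cW^0}^2\lesssim a_\eta(\bfm,\bfm)$ for all real $\bfm\in\cV^0_\circ$.
\end{lem}
\begin{proof}
For $\ep=0$ this is Korn's inequality on the torus. For $\ep>0$ let $w=(\sR\bfm)\circ\mathfrak{F}^{-1}$. Then $\norm{w}_{H^1(\Omega)}^2$ is comparable to $\ep\norm{\bfm}_{\cW^0}^2$, and
\[
\ep\,a_\eta(\bfm,\bfm)=\frac12\int_\Omega|\mathbb{D}w|^2+\ep A\int_{\Sigma_b}|w|^2.
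\]
The field $w$ is solenoidal and tangent to $\pd\Omega$. Therefore $\frac12\int|\mathbb{D}w|^2$ and $\int|\bgrad w|^2$ differ by the boundary integral of the second fundamental form evaluated at $w$; see \cite[Theorem 3.1.1.1]{Gris}. As $\eta$ is bounded in $C^2$, that form is $O(\ep)$. Integration along vertical segments gives
\[
\int_\Omega|w|^2+\ep\int_{\pd\Omega}|w|^2\lesssim\ep\int_{\Sigma_b}|w|^2+\ep^2\int_\Omega|\pd_yw|^2.
\]
Hence $\norm{w}_{H^1(\Omega)}^2\lesssim\ep\,a_\eta(\bfm,\bfm)+\ep^2\norm{w}_{H^1(\Omega)}^2$, and the last term can be absorbed.
\end{proof}

We now solve the Stokes problem under a frozen surface. The normal stress $P$ appears as the multiplier for the constraint $\grad\cdot\bar m=0$.

\begin{prop}[The frozen surface problem]\label{prop:linear}
For every $M$ there are $\ep_0,\varrho>0$ with the following property. Let $0\le\ep\le\ep_0$, let $\eta$ lie in the complex $\varrho$-neighborhood of the $M$-admissible functions, and let $r\in\{0,\dots,s\}$. For each $\ell\in(\cV^{-r})^*$ there is a unique $(\bfm,P)\in\cV^r_\circ\times\z H^r_-$ such that
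\begin{equation}\label{linear}
a_\eta(\bfm,\bphi)-\int_\T P\,\grad\cdot\bar\phi=\ell(\bphi)
\end{equation}
for all $\bphi\in\cV^0$ that are trigonometric polynomials in $x$. The solution is holomorphic in $(\eta,\ell)$, and
\[
\norm{\bfm}_{\cW^r}+\norm{P}_{H^r_-}\lesssim\norm{\ell}_{(\cV^{-r})^*}.
\]
If $P\in L^2$, then~\eqref{linear} holds for all $\bphi\in\cV^0$.
\end{prop}
\begin{proof}
First let $\eta$ be admissible. By Lemma~\ref{lem:korn} and the Lax-Milgram theorem, there is a unique $\bfm\in\cV^0_\circ$ with $a_\eta(\bfm,\cdot)=\ell$ on $\cV^0_\circ$, and it obeys the bound for $r=0$.

Suppose that the bound on $\bfm$ holds for some $r\le s-1$, and let $\ell\in(\cV^{-r-1})^*$. Let $\mathsf{T}$ be translation by $te_j$, and let $a_\eta^{\mathsf T}$ be the form with translated coefficients. For $\bphi\in\cV^0_\circ$ we have
\[
a_\eta\Big(\frac{\mathsf{T}\bfm-\bfm}{t},\bphi\Big)=\ell\Big(\frac{\mathsf{T}^{-1}\bphi-\bphi}{t}\Big)-\frac{a_\eta^{\mathsf T}-a_\eta}{t}(\mathsf{T}\bfm,\bphi).
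\]
The form $a_\eta$ is multilinear in its coefficients, and their difference quotients are bounded in $\cW^{s-1}$. By Lemma~\ref{lem:products}, the right side is bounded in $(\cV^{-r})^*$ uniformly in $t$. The bound on $\bfm$ for $r+1$ follows.

To find $P$, define for mean zero $\theta$
\[
\mathcal{B}\theta=(\pd_z\mathcal{E}\grad\Delta^{-1}\theta,\,-\ep\mathcal{E}\theta),
\]
with $\mathcal{B}=\grad\Delta^{-1}$ when $\ep=0$. By Lemma~\ref{lem:extension}, $\mathcal{B}$ is uniformly bounded from $\z H^{-r}_+$ to $\cV^{-r}$. It is a right inverse of $\bphi\mapsto\grad\cdot\bar\phi$. Define $P$ by $\int P\theta=a_\eta(\bfm,\mathcal{B}\theta)-\ell(\mathcal{B}\theta)$. The bound on $P$ follows by duality. Equation~\eqref{linear} holds because $\bphi-\mathcal{B}\grad\cdot\bar\phi\in\cV^0_\circ$, and it clearly determines $P$.

For complex $\eta$ near an admissible $\eta_*$, Cauchy's estimate makes $a_\eta-a_{\eta_*}$ small on $\cV^r\times\cV^{-r}$, and we conclude with a Neumann series. The last assertion follows by density.
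\end{proof}

\section{Fixed point reformulation and reduction}\label{sec:fixed}

\subsection{The fixed point map}\label{sec:map}

Define
\[
\cX=\cA^s\times\z H^{s+1}_+,\qquad\cY=\cV^s_\circ\times\z H^{s+2}_-.
\]
An element of $\cX$ is written $X=(\bfm,\eta)$, where $\bfm=(m,m_\perp)$. We write $\cX_\ep$ when the dependence on $\ep$ matters. Let $\cU_\ep(M)$ be the convex open set of real $(X,\lambda)$ with $\norm{X}_{\cX}<M$, $|\lambda|<M$, and $\min h>1/M$.

The applied stress splits as $T\mathcal{N}=\ep(\mathsf{t},0)+\mathsf{p}\mathcal{N}$, where
\[
\mathsf{p}=\psi-\ep^2\xi\cdot\grad\eta,\qquad\mathsf{t}=\xi+(\mathsf{p}I-\tau)\grad\eta,
\]
and the data are evaluated at $(x,\eta(x))$. Given $(X,\lambda)$ and $\ep>0$, define
\begin{multline*}
\ell(\bphi)=\int_SJ(\sR\bfm\otimes\sR\bfm):\bgrad^*\sR\bphi-A\gamma\int_{z=0}\br{B}\,e_1\cdot\sR\bphi\\
+\kappa\int_Sf(\cdot,Y)\cdot\phi+\kappa\int_{z=1}\mathsf{t}\cdot\phi/J-\kappa\int_\T\mathsf{p}\,\grad\cdot\bar\phi.
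\end{multline*}
For $\ep=0$ we put $U=m/h$ and
\[
\ell(\phi)=\int_\T hU\otimes U:\grad(\phi/h)+(\kappa\Phi-A\gamma e_1)\cdot\phi/h.
\]
Let $(\bfm',P')$ be the solution to~\eqref{linear} for this $\eta$ and $\ell$. We set
\begin{equation}\label{Tdef}
\cT_\ep(X,\lambda)=(\bfm',\eta'),\qquad\eta'=(G-\sigma\Delta)^{-1}\big(P'+\sigma(\mathcal{C}_\ep(\eta)-\Delta\eta)\big).
\end{equation}

\begin{prop}[Fixed point reformulation]\label{prop:fixed}
For every $M$ there are $\ep_0,\varrho,M_1>0$ such that the following hold for $0\le\ep\le\ep_0$.
\begin{enumerate}
\item On the complex $\varrho$-neighborhood of $\cU_\ep(M)$, the map $\cT_\ep$ is holomorphic with values in $\cY$ and is bounded uniformly in $\ep$. This holds for every integer $s\ge3$.
\item If $(X,\lambda)\in\cU_\ep(M)$ and $X=\cT_\ep(X,\lambda)$, then $w=(\sR\bfm)\circ\mathfrak{F}^{-1}$ (respectively $U=m/h$ if $\ep=0$) defines a solution in $\sS_\ep(M_1)$ with discharge $\bar m$.
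\item Every solution in $\sS_\ep(M)$ arises in this way from a fixed point in $\cU_\ep(M_1)$.
\end{enumerate}
\end{prop}
\begin{proof}
The data are entire, so their compositions with $Y$ and $\eta$ are given by power series in the algebras $\cA^s$ and $H^s$. By Lemmas~\ref{lem:products} and~\ref{lem:coefficients}, $\ell$ is a bounded holomorphic function of $(X,\lambda)$ with values in $(\cV^{-s})^*$. The first item now follows from Proposition~\ref{prop:linear} and Lemma~\ref{lem:coefficients}.

The pair $X$ is a fixed point exactly when $\bfm\in\cV^s_\circ$ and
\begin{equation}\label{weak}
a_\eta(\bfm,\bphi)-\int_\T(G\eta-\sigma\mathcal{C}_\ep(\eta))\grad\cdot\bar\phi=\ell(\bphi)\quad\text{for all }\bphi\in\cV^0.
\end{equation}
For $\ep=0$ this is~\eqref{SW}, and fixed points are smooth because $\cT_0$ gains a derivative for every $s$. For $\ep>0$, by~\eqref{piola}, it is the identity obtained by multiplying~\eqref{NS} by a solenoidal field tangent to $\Sigma_b$, integrating by parts, and dividing by $\ep$.

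Consider a fixed point with $\ep>0$. The first item and~\eqref{basic} bound $\eta$ in $H^{s+3/2}$, so $\pd\Omega$ is of class $C^s$. Taking $\bphi\in\cV^0_\circ$ in~\eqref{weak} shows that $w\in H^1\cap L^\infty$ is a weak solution of the Stokes system with zero normal velocity, a force in $L^2$, and a tangential stress in $H^{1/2}$. Such a solution and its pressure lie in $H^2\times H^1$ \cite{BdV}. The $L^p$ and Schauder theory of \cite{ADN} then gives $(w,p)\in C^2\times C^1$. Integrating by parts in~\eqref{weak} for general $\bphi$ yields the normal stress condition up to a constant, which we absorb into $p$. This proves the second item.

For the third item, take a solution in $\sS_\ep(M)$, and let $W=w\circ\mathfrak{F}$ and $\bfm=\sR^{-1}W$. (If $\ep=0$, let $W=U$ and $\bfm=hU$.) Then $\bfm\in\cV^1_\circ$ and~\eqref{weak} holds, so we only need to bound $W$ in $\cW^s$. When $\bphi=\bfm$, the inertial and normal stress terms vanish. Lemma~\ref{lem:korn} thus gives $\norm{W}_{\cW^0}\lesssim1$. By Proposition~\ref{prop:linear},
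\[
\norm{W}_{\cW^r}\lesssim1+\norm{W\otimes W}_{\cH^r}\quad\text{for }0\le r\le s.
\]
Since $S$ has dimension at most three and $\norm{\cdot}_{H^1(S)}\lesssim\norm{\cdot}_{\cW^0}$, we have
\[
\norm{W\otimes W}_{\cH^1}\lesssim\norm{W}_{L^6}\norm{(W,\grad W)}_{L^3}\lesssim\norm{W}_{\cW^0}^{3/2}\norm{W}_{\cW^1}^{1/2}.
\]
Hence $\norm{W}_{\cW^1}\lesssim1$. This bounds $W$ in $L^2_zH^2_x\cap H^1_zH^1_x$, which embeds in $\cA^{3/2}\subset L^\infty$. The tame estimate now gives $\norm{W\otimes W}_{\cH^r}\lesssim\norm{W}_{\cH^r}\le\norm{W}_{\cW^{r-1}}$, and induction on $r$ finishes the proof.
\end{proof}

\subsection{Consistency}

Define $\sM(\bfm,\eta)=(\bar m,\eta)\in\cX_0$. We also regard $\sM X$ as an element of $\cX_\ep$, with perpendicular component zero.

\begin{prop}[Consistency]\label{prop:consistency}
Let $(X,\lambda)\in\cU_\ep(M)$ satisfy $\norm{X-\sM X}_{\cX}\le M\ep$, where $\ep>0$ is small in terms of $M$. Write $\cT_\ep(X,\lambda)=(\bfm',\eta')$ and $v'=m'/J$. Then
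\[
\norm{v'-\bar m'/h}_{\cA^{s-3}}+\norm{\sM\cT_\ep(X,\lambda)-\cT_0(\sM X,\lambda)}_{H^{s-3}\times H^{s-2}}\lesssim\ep^2.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the equation in components.} Write $\sR\bfm=(v,v_\perp)$ and $U=\bar m/h$. The hypothesis and Lemma~\ref{lem:coefficients} give
\begin{equation}\label{input}
\norm{v-U}_{\cA^s}+\norm{v_\perp}_{\cA^s}\lesssim\ep.
\end{equation}
Let $\zeta$ be a horizontal field in $H^1_zH^2_x$, and let $\bphi\in\cV^0$ have horizontal part $J\zeta$. Then $\sR\bphi=(\zeta,\ep\theta)$, where
\[
\theta=\grad Y\cdot\zeta-\int_0^z\grad\cdot(J\zeta),\qquad\pd_z\theta=-J\grad^*\cdot\zeta,\qquad\grad^*\theta=\grad\theta+(\grad^*\cdot\zeta)\grad Y.
\]
By Lemma~\ref{lem:products}, for $0\le r\le s-2$,
\begin{equation}\label{testbound}
\norm{\grad^*\zeta}_{\cH^{-r-1}}+\norm{\theta}_{\cA^{-r-1}}+\norm{\grad^*\theta}_{\cH^{-r-2}}\lesssim\norm{\zeta}_{H^1_zH^{-r}_x}.
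\end{equation}
The same formulas apply to $\sR\bfm'=(v',\ep\omega)$. As $\bfm'$ is bounded in $\cW^s$, they show that $\grad^*v'$ is bounded in $\cH^s$, $\omega$ in $\cA^s$, and $\grad^*\omega$ in $\cH^{s-1}$. Hence the total shear stress
\[
\varsigma=(\ep J)^{-1}\pd_zv'+\ep\grad^*\omega-v_\perp v
\]
is bounded in $\cH^{s-1}$. Also, $P'$ is bounded in $H^{s-1/2}$. Using incompressibility to eliminate $\pd_z\omega$ and $\pd_z\theta$, we write equation~\eqref{linear} as
\begin{multline}\label{components}
\int_S\varsigma\cdot\ep^{-1}\pd_z\zeta+\int_SJ\big[(\mathbb{S}^*v'-v\otimes v+v_\perp^2I):\grad^*\zeta+\ep\,\varsigma\cdot\grad^*\theta\big]\\
+A\int_{z=0}\br{B}\big[(v'+\gamma e_1)\cdot\zeta+\ep^2\omega\theta\big]\\
=\int_\T(P'-\kappa\mathsf{p})\grad\cdot\overline{J\zeta}+\kappa\int_SJf(\cdot,Y)\cdot\zeta+\kappa\int_{z=1}\mathsf{t}\cdot\zeta.
\end{multline}

\emph{Step 2: the shear is small.} Take $\zeta=\ep\int_0^z\Psi$ with $\Psi$ smooth. The first term in~\eqref{components} is $\int\varsigma\cdot\Psi$. By~\eqref{testbound} with $r=s-3$, all other terms are $O(\ep)\norm{\Psi}_{\cH^{3-s}}$. Therefore $\norm{\varsigma}_{\cH^{s-3}}\lesssim\ep$, and~\eqref{input} gives $\norm{\pd_zv'}_{\cH^{s-3}}\lesssim\ep^2$. The function $U'=\bar m'/h$ is the vertical average of $v'$ with weight $J/h$, so
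\begin{equation}\label{shear}
\norm{v'-U'}_{H^1_zH^{s-3}_x}\lesssim\ep^2.
\end{equation}
This proves the first estimate.

\emph{Step 3: columnar test fields.} Now let $\zeta$ be independent of $z$. The first term in~\eqref{components} vanishes, and $\overline{J\zeta}=h\zeta$. We have the exact identities
\[
\overline{Jf(\cdot,Y)}=\int_{-1-\beta}^\eta f(\cdot,y)\,\mathrm{d}y,\qquad\overline{Jv\otimes v}=hU\otimes U+\overline{J(v-U)\otimes(v-U)}.
\]
By~\eqref{shear}, $\mathbb{S}^*v'=\mathbb{S}U'+O(\ep^2)$ in $\cH^{s-4}$. The term containing $\ep\varsigma$ is $O(\ep^2)\norm{\zeta}_{H^{5-s}}$, by Step 2 and~\eqref{testbound} with $r=s-5$. The quantities $\br{B}$, $\mathsf{p}$, and $\mathsf{t}$ differ from their values at $\ep=0$ by $O(\ep^2)$ in $H^s$.

Together with~\eqref{input} and~\eqref{shear}, these facts show that $(\bar m',P')$ solves~\eqref{linear} for $\ep=0$. Its right side differs from the functional $\ell$ of $(\sM X,\lambda)$ by $O(\ep^2)$ in $(H^{5-s})^*$. Proposition~\ref{prop:linear}, with $\ep=0$ and $r=s-4$, bounds the resulting error in $(\bar m',P')$ by $O(\ep^2)$ in $H^{s-3}\times H^{s-4}$. The estimate for $\eta'$ follows from~\eqref{Tdef} and the last assertion of Lemma~\ref{lem:coefficients}.
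\end{proof}

\subsection{Finite dimensional reduction}\label{sec:reduction}

Let $\Pi=\Pi_N\sM$, which projects $\cX$ onto $F_N$. For $(\bfm,\eta)\in\cY$ the component $m_\perp$ vanishes at $z=0$. Using this,~\eqref{basic}, and the bound $\br{\ep k}/\br{k}\le N^{-1}+\ep$ for $|k|>N$, we obtain
\begin{equation}\label{gain}
\norm{X-\sM X}_{\cX}\lesssim\ep\norm{X}_{\cY},\qquad\norm{X-\Pi X}_{\cX}\lesssim(N^{-1}+\ep)\norm{X}_{\cY},
\end{equation}
with constants independent of $N$.

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $M_1$ be given by Proposition~\ref{prop:fixed}, and set $\cO=\cU_0(2M_1)\cap(F_N\times\R^2)$. This set is convex, and it lies in $\cU_\ep(3M_1)$ when $\ep N\le1$. Let $\varrho$ be the radius in the first item of Proposition~\ref{prop:fixed} for $3M_1$. Decrease it so that real points within $\varrho$ of $\cU_\ep(3M_1)$ lie in $\cU_\ep(4M_1)$, and so that $\norm{\theta}_{H^{s+1}}\le\varrho$ implies $\norm{\theta}_{L^\infty}\le1/(4M_1)$.

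We choose $N$ large, and then $\ep_0\le1/N$ small, so that two conditions hold.
\begin{enumerate}[(a)]
\item For $0\le\ep\le\ep_0$, we have $\norm{(1-\Pi)\cT_\ep}_{\cX}\le\varrho/8$ on the complex $\varrho$-neighborhood of $\cU_\ep(3M_1)$.
\item On $\cU_0(4M_1)$, the map $(1-\Pi_N)\cT_0$ is Lipschitz in $X$ with constant $1/2$ for the norm of $H^{s-3}\times H^{s-2}$.
\end{enumerate}
Condition (a) can be met by~\eqref{gain}. For (b), apply the first item of Proposition~\ref{prop:fixed} with $s-3$ in place of $s$. With Cauchy's estimate and convexity, it shows that $\cT_0$ is Lipschitz from $H^{s-3}\times H^{s-2}$ to $H^{s-2}\times H^{s-1}$ on this set.

Let $(\sx,\lambda)$ lie in the complex $\varrho/4$-neighborhood of $\cO$. By (a) and Cauchy's estimate, the map
\[
Z\mapsto(1-\Pi)\cT_\ep(\sx+Z,\lambda)
\]
is a contraction, with constant $1/4$, of the closed ball of radius $\varrho/4$ in $\ker\Pi$. Its fixed point $Z_\ep(\sx,\lambda)$ is holomorphic, and it is real at real points. Define
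\[
X_\ep(\sx,\lambda)=\sx+Z_\ep(\sx,\lambda),\qquad g_\ep(\sx,\lambda)=\sx-\Pi\cT_\ep(X_\ep(\sx,\lambda),\lambda).
\]
Cauchy's estimate bounds all derivatives of $X_\ep$ and $g_\ep$ on $\cO$, uniformly in $\ep$.

If $g_\ep(\sx,\lambda)=0$, then $X_\ep$ is a fixed point of $\cT_\ep$ in $\cU_\ep(4M_1)$. It therefore gives a solution in some $\sS_\ep(M')$ with low modes $(\sx,\lambda)$. Let $\mathscr{Z}_\ep$ be the set of these solutions.

Conversely, a solution in $\sS_\ep(M)$ gives a fixed point $X$ with $(X,\lambda)\in\cU_\ep(M_1)$. By (a) we have $\norm{X-\Pi X}_{\cX}\le\varrho/8$. Thus $\sx=\Pi X$ has norm at most $M_1$ in $\cX_0$ and depth at least $3/(4M_1)$, so $(\sx,\lambda)$ lies in a fixed compact subset of $\cO$. Uniqueness for the contraction gives $X=X_\ep(\sx,\lambda)$, and hence $g_\ep(\sx,\lambda)=0$. This proves the first item.

Now fix any $(\sx,\lambda)\in\cO$. Since $X_\ep-\sM X_\ep=(1-\sM)\cT_\ep(X_\ep,\lambda)$, the first bound in~\eqref{gain} allows us to apply Proposition~\ref{prop:consistency}. It gives
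\[
\sM X_\ep=\sx+(1-\Pi_N)\cT_0(\sM X_\ep,\lambda)+O(\ep^2)\quad\text{in }H^{s-3}\times H^{s-2}.
\]
The pair $X_0$ satisfies the same equation with no error, so (b) yields
\begin{equation}\label{Xclose}
\norm{\sM X_\ep(\sx,\lambda)-X_0(\sx,\lambda)}_{H^{s-3}\times H^{s-2}}\lesssim\ep^2\quad\text{on }\cO.
\end{equation}
Proposition~\ref{prop:consistency} and the Lipschitz bound for $\cT_0$ then give $|g_\ep-g_0|\lesssim\ep^2$. This proves the second item. The third follows from~\eqref{Xclose}, the Lipschitz continuity of $X_0$, and the bounds~\eqref{input} and~\eqref{shear} at a fixed point.
\end{proof}

\begin{lem}[Kernels]\label{lem:kernel}
At a solution in $\mathscr{Z}_0$, passing to low modes is an isomorphism from the solution space of the linearization of~\eqref{SW} onto $\ker Dg_0$. In particular, $D_{\sx}g_0$ is invertible at a nondegenerate solution, and $Dg_0$ is surjective at a regular one.
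\end{lem}
\begin{proof}
Differentiate~\eqref{linear} and~\eqref{Tdef} at the fixed point. By the uniqueness in Proposition~\ref{prop:linear}, the equation $\dot X=D\cT_0(\dot X,\dot\lambda)$ is equivalent to the linearization of~\eqref{SW} in the variables $(q,\eta,\lambda)$. Its solutions are smooth, because $D\cT_0$ gains a derivative for every $s$. The high frequency part of this equation has the unique solution $(1-\Pi)\dot X=DZ_0(\Pi\dot X,\dot\lambda)$. The low frequency part then reads $Dg_0(\Pi\dot X,\dot\lambda)=0$. The last sentence follows by counting dimensions.
\end{proof}

\section{Large solutions to the shallow water system}\label{sec:large}

\subsection{Compactness}

The next lemma is essentially contained in \cite[Section 5.2]{ST}. We recall the argument, since we allow general $\sigma$ and need higher regularity.

\begin{lem}[Compactness]\label{lem:compact}
Every solution to~\eqref{SW} in $H^2\times H^3$ with $h>0$ is smooth. For each $R$, the set of solutions with $\gamma=0$ and $\Theta\le R$ is compact in $C^\infty\times\R$.
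\end{lem}
\begin{proof}
Write~\eqref{SW} in the form
\begin{equation}\label{semilinear}
\begin{cases}
\grad\cdot U=-U\cdot\grad\log h,\\
U-\grad\cdot\mathbb{S}U+(G-\sigma\Delta)\grad\eta=U-U\cdot\grad U+\mathbb{S}U\grad\log h+(\kappa\Phi-AU-A\gamma e_1)/h.
\end{cases}
\end{equation}
By Fourier series and the multiplier theorem, the operator on the left is an isomorphism from $W^{j+2,p}\times\z W^{j+3,p}$ to $\z W^{j+1,p}\times W^{j,p}$ for $j\ge0$ and $1<p<\infty$. If $(U,\eta)\in H^j\times H^{j+1}$ with $j\ge2$, the right side lies in $H^j\times H^{j-1}$. We thus gain one derivative at a time, with bounds.

Suppose that $\gamma=0$ and $\Theta\le R$. If $b=\pd_y\tilde b$, then $b(\cdot,\eta)\pd_j\eta=\pd_j(\tilde b(\cdot,\eta))-(\pd_j\tilde b)(\cdot,\eta)$. It follows that $\Phi$ is bounded in $H^{-1}$. Testing the momentum equation with $U$ then bounds $U$ in $H^1$.

Next, $\norm{\grad\eta}_{L^4}^2\lesssim\norm{\eta}_{L^\infty}\norm{\eta}_{H^2}$, and so $\norm{\grad\eta/h}_{H^1}\lesssim\norm{\eta}_{H^2}$. Testing with $\grad\eta/h$ therefore bounds $\eta$ in $H^2$. The right side of~\eqref{semilinear} is now bounded in $W^{1,3/2}\times L^{3/2}$. One application of the isomorphism bounds it in $H^1\times L^2$, and the previous paragraph applies.
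\end{proof}

For the rest of this section we are in the gravity driven case, so that $\Phi=he_1$.

\subsection{Absence of drying in one dimension}

When $d=1$ the discharge $q=hU$ is a constant. After division by $h$, the momentum equation becomes
\begin{equation}\label{ode}
\Big(\frac{q^2}{2h^2}+G\eta-\sigma\eta''\Big)'+\frac{Aq}{h^2}+\frac{A\gamma}{h}+\frac{4q}{h}(\log h)''=\kappa.
\end{equation}

\begin{prop}[A priori depth bounds]\label{prop:planar}
Let $d=1$ and $\gamma=0$. There is $C=C(\beta,A,G,\sigma,L_1)$ such that every solution to~\eqref{SW} satisfies
\[
\max h+\frac{1}{\min h}\le C(1+|\kappa|).
\]
\end{prop}
\begin{proof}
Let $\mathcal{I}=\int Ah^{-2}+4(h')^2h^{-3}$. Integrating~\eqref{ode} gives
\begin{equation}\label{power}
q\,\mathcal{I}=\kappa L_1.
\end{equation}
If $q=0$, then $\kappa=0$ and $\eta=0$. So assume that $q\neq0$.

Multiply~\eqref{ode} by $\eta=h-(1+\beta)$ and integrate. The gravity and capillary terms contribute nothing. Neither does the forcing, because $\int\eta=0$. Against $h$, the three remaining terms contribute $Aq\int h^{-1}$. Against $1+\beta$ we integrate by parts, using
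\[
\int(1+\beta)\frac{(\log h)''}{h}=\int(1+\beta)\frac{(h')^2}{h^3}-\int\frac{\beta''}{h}.
\]
After dividing by $q$ we arrive at the identity
\begin{equation}\label{key}
\int(1+\beta)\Big(\frac{A}{h^2}+\frac{4(h')^2}{h^3}\Big)=\int\frac{A+4\beta''}{h}+\frac q2\int\frac{\beta'}{h^2}.
\end{equation}
Its left side is at least $\mathcal{I}$. If $|q|\norm{\beta'}_{L^\infty}\le A$, its right side is at most $C\mathcal{I}^{1/2}+\mathcal{I}/2$, and so $\mathcal{I}\le C$. Otherwise~\eqref{power} gives $\mathcal{I}\le C|\kappa|$. In either case
\[
\frac{1}{\min h}\lesssim\norm{h^{-1/2}}_{H^1}^2\lesssim\mathcal{I}^{1/2}+\mathcal{I}\lesssim1+|\kappa|.
\]

For the upper bound, Jensen's inequality gives $\mathcal{I}\gtrsim1$, so $|q|\lesssim|\kappa|$ by~\eqref{power}. Multiply~\eqref{ode} by $h'$, as in the entropy estimate of Bernis and Friedman \cite{BF}. The drag, viscous, and forcing terms become exact derivatives, and we find
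\[
G\int\eta'h'+\sigma\int\eta''h''=q^2\int\frac{(h')^2}{h^3}\le\frac{q\kappa L_1}{4}\lesssim\kappa^2.
\]
Since $h=1+\beta+\eta$, this yields $\norm{\eta}_{H^2}\lesssim1+|\kappa|$.
\end{proof}

\subsection{Fast flows in two dimensions}

Let $d=2$ and $\gamma=0$. In this subsection constants are independent of $\kappa\ge1$, and unlabeled norms are those of $L^2$. The maximum principle gives $V\ge1/A$. Introduce unknowns $(n,\rho)\in H^2\times\z H^3$ by
\[
h=H+\rho,\qquad U=\kappa Ve_1+n/h,\qquad\text{so that}\quad\eta=\rho-\beta^\sharp.
\]
Put $\varpi=(G-\sigma\Delta)\beta^\sharp$. The continuity equation becomes $\kappa V\pd_1\rho+\grad\cdot n=0$. Using it and the equation for $V$, we write the momentum equation as
\[
\kappa\big[V\pd_1n+V'n_2e_1-\grad\cdot(\rho\,\mathbb{S}(Ve_1))-\rho e_1\big]+\mathcal{Q}(n,\rho)=h\grad\varpi,
\]
where
\[
\mathcal{Q}(n,\rho)=\grad\cdot(n\otimes n/h)+An/h-\grad\cdot(h\mathbb{S}(n/h))+h(G-\sigma\Delta)\grad\rho.
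\]
Every term containing $\kappa$ is linear. The map $\mathcal{Q}$ does not depend on $\kappa$ and is analytic from a neighborhood of zero in $H^2\times H^3$ to $L^2$. Write $\mathcal{Q}=D\mathcal{Q}(0)-\mathcal{R}$, so that $\mathcal{R}$ vanishes to second order at zero. The system then reads
\begin{equation}\label{fastsystem}
\mathcal{L}(n,\rho)=\big(0,\ H\grad\varpi+\rho\grad\varpi+\mathcal{R}(n,\rho)\big),
\end{equation}
where $\mathcal{L}$ collects the linear terms on the left sides of the two equations. The coefficients of $\mathcal{L}$ depend only on $x_2$, so $\mathcal{L}$ commutes with streamwise averaging.

Let $\Lambda$ be the Fourier multiplier with symbol $(\kappa|k_1|+|k|^2)^{1/2}$. On frequencies with $k_1\neq0$ we have $\Lambda^2\gtrsim\kappa$. For $\Xi=(n,\rho)$ define
\[
\norm{\Xi}_*=\norm{\Lambda^2n^\sharp}+\norm{\Lambda^3\rho^\sharp}+\kappa^{1/4}\big(\norm{n_2^\flat}_{H^2}+\norm{\rho^\flat}_{H^3}\big)+\kappa^{-1/4}\norm{n_1^\flat}_{H^2}.
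\]

\begin{lem}[Linear estimate]\label{lem:fast}
For large $\kappa$, the operator $\mathcal{L}:H^2\times\z H^3\to\z H^1\times L^2$ is invertible and
\[
\norm{\mathcal{L}^{-1}(0,F)}_*\lesssim\norm{F}+\kappa^{3/4}\norm{F_2^\flat}.
\]
\end{lem}
\begin{proof}
\emph{Step 1: streamwise means.} Suppose that $\mathcal{L}(n,\rho)=(0,F)$, where all functions depend only on $x_2$. Then $n_2$ is constant, and
\begin{align*}
n_2\big[A/H-4(H(1/H)')'\big]+H(G\rho-\sigma\rho'')'&=F_2,\\
An_1/H-(H(n_1/H)')'&=F_1+\kappa\big(\rho+(V'\rho)'-V'n_2\big).
\end{align*}
Divide the first equation by $H$ and integrate. The coefficient of $n_2$ is $\int AH^{-2}+4(H')^2H^{-3}>0$. Hence $|n_2|+\norm{\rho}_{H^3}\lesssim\norm{F_2}$. The second equation then gives $\norm{n_1}_{H^2}\lesssim\norm{F_1}+\kappa\norm{F_2}$.

\emph{Step 2: fluctuations.} Suppose that $\mathcal{L}(n,\rho)=(b,F)$, where all functions have zero streamwise mean. We claim that, for large $\kappa$,
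\begin{equation}\label{fluct}
\norm{\Lambda^2n}+\norm{\Lambda^3\rho}\lesssim\norm{\Lambda b}+\norm{F}.
\end{equation}
Call an expression \emph{negligible} if it is bounded by a multiple of $\norm{\Lambda n}+\norm{\Lambda^2\rho}$. Such expressions can be absorbed for large $\kappa$. Up to terms of negligible norm in the second equation, the system is
\begin{equation}\label{principal}
\begin{cases}
\kappa V\pd_1\rho+\grad\cdot n=b,\\
\kappa V\pd_1n-\Delta n-3\grad\grad\cdot n-\sigma H\grad\Delta\rho+\kappa V'(n_2-\pd_2\rho)e_1=F.
\end{cases}
\end{equation}

First freeze $V$, $V'$, and $H$ at a point and pass to Fourier coefficients. Let $\omega=\kappa Vk_1$, so that $|\omega|+|k|^2$ is comparable to $\Lambda^2$. The first equation gives $k\cdot n=-\mathrm{i}b-\omega\rho$. Taking the product of the second with $k$, we find
\[
\mathrm{i}\big(\sigma H|k|^4-\omega^2+4\mathrm{i}\omega|k|^2\big)\rho=k\cdot F+\mathrm{i}(\mathrm{i}\omega+4|k|^2)b-\kappa k_1V'(n_2-\mathrm{i}k_2\rho).
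\]
The factor multiplying $\rho$ is homogeneous of degree two in $(\omega,|k|^2)$ and vanishes only at the origin. Its modulus is therefore comparable to $\Lambda^4$, and so
\[
\Lambda^3|\rho|\lesssim|F|+\Lambda|b|+\Lambda|n_2|+\Lambda^2|\rho|.
\]
The two components of the second equation in~\eqref{principal} give
\[
\Lambda^2|n_2|\lesssim|F|+\Lambda|b|+\Lambda^3|\rho|,\qquad\Lambda^2|n_1|\lesssim|F|+\Lambda|b|+\Lambda^3|\rho|+\Lambda^2|n_2|.
\]
For large $\Lambda$ these three bounds imply~\eqref{fluct}, uniformly in the freezing point.

Now take a partition of unity in $x_2$, subordinate to intervals on which $V$, $V'$, and $H$ oscillate by at most $\delta$. Apply the frozen estimate to each localized piece. In the norms on the right of~\eqref{fluct}, the commutators with the cutoffs are negligible. The error due to freezing is at most $C\delta$ times the left side of~\eqref{fluct} for that piece, plus negligible terms. Choosing $\delta$ small, summing, and then taking $\kappa$ large proves~\eqref{fluct}.

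\emph{Step 3: conclusion.} The first two steps show that $\mathcal{L}$ is injective and give the stated bound. Moreover, $\mathcal{L}$ is a compact perturbation of
\[
(n,\rho)\mapsto\big(\grad\cdot n,\ n-\grad\cdot\mathbb{S}n-\sigma\grad\Delta(H\rho)\big).
\]
This map is invertible by Fourier series, since subtracting the mean from $H\rho$ defines an automorphism of $\z H^3$. Hence $\mathcal{L}$ has index zero and is invertible.
\end{proof}

\begin{prop}[Fast flows]\label{prop:fast}
For all large $\kappa$, system~\eqref{SW} has a nondegenerate solution satisfying~\eqref{fast}.
\end{prop}
\begin{proof}
Since $\varpi^\flat=0$, we may define $\Xi^1=(n^1,\rho^1)$, with zero streamwise mean, by
\[
\kappa V\pd_1n^1+\kappa V'n_2^1e_1=H\grad\varpi,\qquad\kappa V\pd_1\rho^1=-\grad\cdot n^1.
\]
Then $n^1=O(\kappa^{-1})$ and $\rho^1=O(\kappa^{-2})$ in every Sobolev norm. Consequently $\mathcal{L}\Xi^1=(0,H\grad\varpi-r)$, where $\norm{r}\lesssim\kappa^{-1}$ and $r^\flat=0$. For $\Xi=(n,\rho)$, the sum $\Xi^1+\Xi$ solves~\eqref{fastsystem} exactly when
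\begin{equation}\label{fastfixed}
\Xi=\mathcal{L}^{-1}(0,\mathcal{F}(\Xi)),\qquad\mathcal{F}(\Xi)=r+(\rho^1+\rho)\grad\varpi+\mathcal{R}(\Xi^1+\Xi).
\end{equation}

We need one structural fact. The only term of $\mathcal{Q}_2^\flat$ that contains $n_1$ is
\[
-2\pd_2\big(h\pd_1(n_1/h)\big)^\flat=2\pd_2\big(n_1^\sharp\,\pd_1\log h\big)^\flat.
\]
Therefore $\mathcal{Q}_2^\flat$, and with it $\mathcal{R}_2^\flat$, does not depend on $n_1^\flat$.

We have $\norm{\mathcal{F}(0)}\lesssim\kappa^{-1}$ and $\norm{\mathcal{F}(0)_2^\flat}\lesssim\kappa^{-2}$. By Lemma~\ref{lem:fast}, there is a constant $C_0$ with $\norm{\mathcal{L}^{-1}(0,\mathcal{F}(0))}_*\le C_0/\kappa$. On the ball $\norm{\Xi}_*\le2C_0/\kappa$, the norm of $\Xi^1+\Xi$ in $H^2\times H^3$ is $O(\kappa^{-3/4})$, and it is $O(\kappa^{-1})$ once $n_1^\flat$ is removed. Since $(\dot\rho\grad\varpi)^\flat=(\dot\rho^\sharp\grad\varpi)^\flat$, on this ball we have
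\begin{align*}
\norm{D\mathcal{F}\,\dot\Xi}&\lesssim\norm{\dot\rho}+\kappa^{-3/4}\norm{\dot\Xi}_{H^2\times H^3}\lesssim\kappa^{-1/4}\norm{\dot\Xi}_*,\\
\norm{(D\mathcal{F}\,\dot\Xi)_2^\flat}&\lesssim\norm{\dot\rho^\sharp}+\kappa^{-1}\norm{\dot\Xi}_*\lesssim\kappa^{-1}\norm{\dot\Xi}_*.
\end{align*}
By Lemma~\ref{lem:fast}, the map in~\eqref{fastfixed} has Lipschitz constant $O(\kappa^{-1/4})$. For large $\kappa$ it is thus a contraction of the ball. Its fixed point satisfies~\eqref{fast} and is smooth by Lemma~\ref{lem:compact}. A solution of the linearized system with $\dot\lambda=0$ is fixed by the derivative of the contraction, and so it vanishes.
\end{proof}

\subsection{Roll waves}

\begin{prop}[Large shallow water roll waves]\label{prop:roll}
Let $d=1$, $\beta=0$, and $R>1$. For all large $\sigma$, system~\eqref{SW} has a regular solution with $\kappa,\gamma>0$ and $\max h>R\min h$.
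\end{prop}
\begin{proof}
Set $\delta=\sigma^{-1/2}$ and $(Q,\Gamma,K)=\delta(q,\gamma,\kappa)$. Then $h$ has mean one, and~\eqref{ode} becomes $E'+\delta W=0$, where
\[
E=\frac{Q^2}{2h^2}+\delta^2Gh-h'',\qquad W=\frac{AQ}{h^2}+\frac{A\Gamma}{h}+\frac{4Q}{h}(\log h)''-K.
\]
For every positive periodic $h$ we have
\begin{equation}\label{orth}
\int E'=\int hE'=0.
\end{equation}

\emph{Step 1: the limiting wave.} When $\delta=0$, the equation $E=c$ has the periodic solution given by $h(h')^2=2c(h-1)(2R-h)$, for $c=1$ and $Q^2=4R$. Its maximum is $2R$ times its minimum. The equation is invariant under
\begin{equation}\label{scaling}
(h,Q,c)\mapsto(a\,h(b\,\cdot),\ a^{3/2}bQ,\ ab^2c),\qquad a,b>0.
\end{equation}
We thus obtain a solution $(h_*,Q_*)$ with period $L_1$, mean one, the same ratio $2R$, and $Q_*<0$.

Let $\mu_1$, $\mu_2$, and $\mu$ be the means of $h_*^{-1}$, $h_*^{-2}$, and $4(h_*')^2h_*^{-3}$. Jensen's inequality gives $\mu_1>1$ and $\mu_2>\mu_1^2$. At $(h_*,Q_*)$, the conditions $\int W=\int hW=0$ form an invertible linear system for $(\Gamma,K)$. Its solution is
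\[
K_*=-Q_*\frac{A(\mu_2-\mu_1^2)+\mu}{\mu_1-1}>0,\qquad\Gamma_*=\frac{K_*}{A}-Q_*\mu_1>0.
\]

\emph{Step 2: desingularization.} Let $\mathsf{P}$ be the orthogonal projection of $L^2$ onto $\{1,h_*\}^\perp$. For $h\in1+\z H^3$ near $h_*$, define
\[
\mathcal{G}(h,Q,\Gamma,K;\delta)=\Big(\mathsf{P}(E'+\delta W),\ \int W,\ \int hW\Big)\in\{1,h_*\}^\perp\times\R^2.
\]
This map is smooth and vanishes at $(h_*,Q_*,\Gamma_*,K_*;0)$. For $\delta\neq0$, identity~\eqref{orth} shows that $\mathcal{G}$ is the image of $E'+\delta W$ under the linear map
\[
u\mapsto\Big(\mathsf{P}u,\ \delta^{-1}\int u,\ \delta^{-1}\int hu\Big),
\]
which is an isomorphism for $h$ near $h_*$. Hence $\mathcal{G}$ and $E'+\delta W$ have the same zeros, and at those zeros their derivatives in $(h,Q,\Gamma,K)$ have the same kernel.

\emph{Step 3: the kernel at $\delta=0$.} The derivative of $\mathcal{G}$ in $(h,Q,\Gamma,K)$ is Fredholm of index two. Indeed, a third order operator from $H^3$ to $L^2$ has index zero, and we have added three parameters and one constraint on the mean.

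Take an element of the kernel at $(h_*,Q_*,\Gamma_*,K_*;0)$, so that $\mathsf{P}\dot E'=0$. Differentiating~\eqref{orth} shows that $\dot E'$ is orthogonal to $1$ and $h_*$. Thus $\dot E$ is a constant $\dot c$, that is,
\[
-\dot h''-Q_*^2h_*^{-3}\dot h+Q_*h_*^{-2}\dot Q=\dot c.
\]
On the real line, the solutions $(\dot h,\dot Q,\dot c)$ of this equation form a space of dimension four. By~\eqref{scaling}, it contains solutions with $\dot h=h_*$ and $\dot h=xh_*'$. No nontrivial combination of these two functions is periodic with mean zero. The solutions with $\dot h$ periodic and of mean zero therefore form a space of dimension at most two. By Step 1, the last two components of $\mathcal{G}$ determine $(\dot\Gamma,\dot K)$ from $(\dot h,\dot Q)$. So the kernel has dimension at most two, and the derivative is surjective.

The implicit function theorem now gives zeros of $\mathcal{G}$ for small $\delta>0$ that converge to $(h_*,Q_*,\Gamma_*,K_*)$ as $\delta\to0$. At these zeros the derivative remains surjective, so its kernel has dimension two. By Step 2 they are the desired regular solutions.
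\end{proof}

\section{Conclusions}\label{sec:conclusions}

\subsection{General forcing}

\begin{proof}[Proof of Theorem~\ref{T2}]
Apply Theorem~\ref{T1} with $M$ so large that the given solution lies in $\sS_0(M)$, and let $\mathbf{x}_0\in\cO$ be its low modes. By Lemma~\ref{lem:kernel}, there is a subspace $E\subset F_N\times\R^2$ that $Dg_0(\mathbf{x}_0)$ maps isomorphically onto $F_N$. In the nondegenerate case we take $E=F_N\times\{0\}$.

Since $g_\ep\to g_0$ in $C^2$ near $\mathbf{x}_0$, for small $\ep$ the map $g_\ep$ has exactly one zero in a fixed small ball about $\mathbf{x}_0$ in $\mathbf{x}_0+E$. Its distance from $\mathbf{x}_0$ is at most $C|g_\ep(\mathbf{x}_0)|\lesssim\ep^2$. The third item of Theorem~\ref{T1} gives the lift. For uniqueness, repeat the argument with $M$ large enough that $\sS_\ep(M)$ contains both the lift and the competing solution. This proves the first two items.

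For the third item, the low modes stay in a compact subset of $\cO$. A subsequence converges to a zero of $g_0$, and~\eqref{error} applies.

For the fourth item, restrict to $\gamma=0$. By Lemma~\ref{lem:compact}, the set $\mathscr{K}$ of solutions to~\eqref{SW} with $\Theta\le R+1$ is compact. Apply Theorem~\ref{T1} with $M$ such that $\mathscr{K}\subset\sS_0(M)$. Define $\Theta_\ep$ on $\cO$ by evaluating~\eqref{Theta} on the surface component of $X_\ep$. By~\eqref{Xclose}, $\Theta_\ep\to\Theta_0$ uniformly.

The zeros of $g_0$ with $\Theta_0\le R+1$ are the low modes of the elements of $\mathscr{K}$, so they form a compact set. Choose a neighborhood $\cO'\Subset\cO$ of this set. Then $g_0$ does not vanish on the compact set $\pd\cO'\cap\{\Theta_0\le R+1\}$, and for small $\ep$ neither does $g_\ep$. Hence every zero of $g_\ep$ on $\pd\cO'$ has $\Theta_\ep\ge R$.

When $\lambda=0$, testing~\eqref{weak} with $\bfm$ gives $\bfm=0$. It follows that $G\eta-\sigma\mathcal{C}_\ep(\eta)=0$, and multiplication by $\eta$ gives $\eta=0$. So $\sx=0$ is the only zero of $g_\ep(\cdot,0)$. For $\lambda=0$ the functional $\ell$ is quadratic in $\bfm$, and $\mathcal{C}_\ep(\eta)-\Delta\eta$ is at least cubic in $\eta$. Therefore $D_X\cT_\ep(0,0)=0$ and $D_{\sx}g_\ep(0,0)=I$, and this zero has degree one.

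By the continuation principle of Leray and Schauder \cite{LS}, for each sign there is a connected set of zeros of $g_\ep$ in $\overline{\cO'}\cap\{\pm\kappa\ge0\}$ that joins the origin to $\pd\cO'$. The continuous map $X_\ep$ carries it to the required set of solutions in $\sS_\ep(M')$.
\end{proof}

\subsection{Gravity driven flow}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $d=1$ and fix $K>0$. By Proposition~\ref{prop:planar}, there is $R\ge2+\max\beta$ such that every solution to~\eqref{SW} with $\gamma=0$ and $|\kappa|\le K$ has $\Theta<R$. The fourth item of Theorem~\ref{T2} provides two connected sets, each containing a solution with $\Theta\ge R$.

For $\ep=0$ these two solutions have $|\kappa|>K$. The same is true for small $\ep>0$. If it were not, the third item of Theorem~\ref{T2} would produce a solution to~\eqref{SW} with $|\kappa|\le K$ and $\Theta\ge R$. The union of the two sets is connected, so $\kappa$ takes every value in $[-K,K]$ on it. This proves the first item.

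The second item follows from Proposition~\ref{prop:fast} and the second item of Theorem~\ref{T2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
By the first item of Theorem~\ref{T2}, the regular solution in Proposition~\ref{prop:roll} lifts. The strict inequalities $\kappa>0$, $\gamma>0$, and $\max h>R\min h$ persist for small $\ep$.
\end{proof}

\end{document}
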